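\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}\newcommand{\ot}{\otimes}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Polynomial growth and $q$-deformations]{Polynomial growth and $q$-deformations for compact quantum groups and inclusions of simple $C^*$-algebras}
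\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov's theorem recognizes virtually nilpotent groups by their growth. We show that growth also recognizes the Drinfeld--Jimbo deformations of compact Lie groups. Consider a compact matrix quantum group of finite Gelfand--Kirillov dimension, not necessarily of Kac type, whose coordinate algebra is a domain or is noetherian. Up to Morita equivalence and finite index, its representation category is the product of that of a $q$-deformed compact Lie group and a pointed category over a nilpotent group. In particular, its Gelfand--Kirillov dimension is an integer. We prove this for unitary tensor categories under a connectedness hypothesis, so it applies to non-amenable standard invariants of inclusions of simple $C^*$-algebras. An example shows that the hypothesis cannot be omitted. The analytic tools are an uncertainty principle and a sum-set inequality.
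\end{abstract}
\maketitle

\noindent{\bf AMS Subject Classification No.:} 46L37, 46L67, 18M20, 16P90, 17B37.

\tableofcontents

\section{Introduction}

The index theory of Jones \cite{Jo}, carried over to $C^*$-algebras by Watatani \cite{Wa}, attaches a tower of finite dimensional relative commutants to a finite index inclusion $B\subset A$ of simple $C^*$-algebras. This tower behaves much like a group, and it has a Fourier transform \cite{BG}. Jiang, Liu and Wu proved uncertainty principles, Young's inequality and sum-set estimates for subfactors \cite{JLW,JLW2}. Bakshi, Guin and Sruthymurali \cite{BGS} established the uncertainty principles and Young's inequality for simple $C^*$-algebras, without assuming extremality. For groups, inequalities of this kind lead to structure theorems, the best known being Gromov's theorem on polynomial growth \cite{Gr,Kl}. One would like to know what slow growth forces in the quantum setting.

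Growth of quantum groups was studied by Banica and Vergnioux \cite{BV} and by D'Andrea, Pinzari and Rossi \cite{DPR}. Wang, Zhang and Zhuang asked for a Gromov theorem for Hopf algebras \cite[Question 0.1]{WZZ}. Besides nilpotent groups, compact Lie groups and finite depth examples, any answer must include the Drinfeld--Jimbo deformations. The earlier characterizations of these deformations known to us start from much of their structure. Kazhdan and Wenzl \cite{KaW} prescribe the fusion rules, as do \cite{NY3,MW}. Rosso \cite{Ro} and Andruskiewitsch and Schneider \cite{AS} use growth, but start from a diagonal braiding or a pointed Hopf algebra. We shall construct the generators and the braiding from growth.

Let $\cC$ be a unitary tensor category generated by an object $S\cong\bar S$ containing $\one$. The length $|X|$ of a simple object is the least $r$ with $X\subset S^{\ot r}$. A dimension function $d$ on $\cC$ has \emph{polynomial growth} if
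\[
v(r)=\sum_{|X|\le r}d(X)^2
\]
is bounded by a polynomial. A unitary tensor functor $\Pi:\cC\to\cP$ gives a dimension function, namely the intrinsic dimension of $\Pi(X)$. We call $\Pi$ \emph{connected} if there is no connected Q-system $Q\ne\one$ in $\cC$ with a unital algebra homomorphism $\Pi(Q)\to\one$. For the forgetful functor of a compact group, this says that the group is connected. Two categories are \emph{commensurable} if they are linked by Morita equivalences and passages to full subcategories of finite index.

We write $K_q$ for a finite product of Drinfeld--Jimbo deformations of compact connected simple Lie groups with trivial centre. Each factor has its own parameter in $(0,1]$.

\begin{thm}\label{main}
Let $\cC$ be a finitely generated unitary tensor category, and let $\Pi:\cC\to\cP$ be a connected unitary tensor functor whose dimension function has polynomial growth. Then $\cC$ is commensurable with
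\[
\Rep K_q\boxtimes\Hilb_\Lambda^\omega
\]
for some $K_q$, some finitely generated torsion-free nilpotent group $\Lambda$ and some $\omega\in H^3(\Lambda,\mathbb T)$. Moreover $v(r)\asymp r^{\dim K+\deg\Lambda}$, where $\deg\Lambda$ is the growth degree of $\Lambda$.
\end{thm}

Every category in the conclusion has a dimension function of polynomial growth. No braiding and no information about the fusion rules is assumed in the theorem.

\begin{crlre}\label{cqg}
Let $\mathbb G$ be a compact matrix quantum group whose Hopf $*$-algebra $\cO(\mathbb G)$ has finite Gelfand--Kirillov dimension. Suppose that $\cO(\mathbb G)$ is noetherian, or that it has no finite dimensional coideal $*$-subalgebra other than $\mathbb C$ (for instance, that it is a domain). Then $\Rep\mathbb G$ is commensurable with some $\Rep K_q\boxtimes\Hilb_\Lambda^\omega$, and the Gelfand--Kirillov dimension is the integer $\dim K+\deg\Lambda$.
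\end{crlre}

For a finite index inclusion $B\subset A$ of simple unital $C^*$-algebras, let $\cC$ be the category of $B$-bimodules generated by $S=A$ \cite{KW}. Thus $\End(S^{\ot k})=B'\cap A_{2k-1}$. Let $\|X\|$ be the norm of the fusion matrix of $X$. Call the inclusion \emph{totally ergodic} if, for each connected Q-system $Q$ in $\cC$, the tower $\End_Q(S^{\ot n}\ot Q)$ generates a factor with respect to its Markov trace. For $Q=\one$, this is ergodicity of the principal graph in the sense of Popa \cite{Po}.

\begin{crlre}\label{incl}
If $B\subset A$ is totally ergodic and $\sum_{|X|\le r}\|X\|^2$ is bounded by a polynomial, then its category of bimodules is commensurable with some $\Rep K_q\boxtimes\Hilb_\Lambda^\omega$.
\end{crlre}

The main difficulty is that $d$ may be smaller than the intrinsic dimension of $\cC$. The difference is measured by a positive operator $a$, the analogue of the derivative of a trace preserving expectation with respect to the minimal one. Sections \ref{s3} and \ref{s4} treat the case $a=1$, which we need as an input. There we adapt ideas of Kleiner \cite{Kl}, Shalom \cite{Sh} and Ozawa \cite{Oz}. Sections \ref{s5} and \ref{s6} contain the main argument. Adjoining $a$ to $\cC$ produces an algebra that plays the role of a quantum flag manifold, as it does in the theory of Poisson boundaries \cite{Iz,To,NY2}. We prove a sum-set inequality in this algebra and deduce that it is finitely generated. We then recover $\cC$ from the tangent space of the algebra at a point, and show that this space is spanned by Chevalley generators. The Appendix shows that Theorem \ref{main} is false without connectedness. We do not classify the disconnected examples.

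\section{Preliminaries}

\subsection{Unitary tensor categories}
We follow \cite{NT,NY1}. Categories are strict rigid $C^*$-tensor categories with simple unit, unless we say otherwise. Subcategories are full and closed under tensor products, conjugates and summands. We write $R:\one\to\bar X\ot X$ and $\bar R:\one\to X\ot\bar X$ for standard solutions, $\Tr$ for the categorical trace and $\tr$ for its normalization. Bending a string with $R$ or $\bar R$ is the \emph{Fourier transform}. It preserves $\|T\|_2=\Tr(T^*T)^{1/2}$. An ind-object is a possibly infinite direct sum of simple objects, and we call it finite if it is an object.

A half-braiding on $V$ is a natural isomorphism $\sigma_X:X\ot V\to V\ot X$ with $\sigma_{X\ot Y}=(\sigma_X\ot1)(1\ot\sigma_Y)$. Objects with a half-braiding form a ribbon category $\cZ(\cC)$, which need not be semisimple. Those with a unitary half-braiding form $\cZ_u(\cC)$. A Q-system $Q$ is connected if it contains $\one$ once. The categories Morita equivalent to $\cC$ are the bimodule categories ${}_Q\cC_Q$ of connected Q-systems. They have the same $\cZ$ and $\cZ_u$ as $\cC$ \cite{Sch,NY1}.

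A subcategory $\cD$ has \emph{finite index} if there is an object $F$ such that every simple object lies in $F\ot D$ for some $D\in\cD$. Equivalently, there are finitely many cosets, where $X$ and $Y$ are in the same coset if $\bar X\ot Y$ has a summand in $\cD$. It follows that $\cD\cap\cB$ has finite index in $\cB$ for every subcategory $\cB$.

In a grading by a group, all components are understood to be nonzero. The neutral component of the universal grading is generated by the objects $X\ot\bar X$ with $X$ simple. A \emph{real grading} is a natural self-adjoint family $\chi_X\in\End(X)$ with $\chi_{X\ot Y}=\chi_X\ot1+1\ot\chi_Y$.

\subsection{Growth}
A dimension function $d$ is positive, additive, multiplicative and invariant under conjugation. For a finite set $E$ of simple objects, put $\vol E=\sum_{X\in E}d(X)^2$. Let $YE$ be the set of simple summands of the objects $Y\ot X$, $X\in E$. For $Y\neq0$ we have the sum-set estimate
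\begin{equation}\label{sumset}
\vol E\le\vol(YE)\le d(Y)^2\vol E .
\end{equation}
The upper bound is clear. The lower bound follows from Frobenius reciprocity, since $d(Y)\vol E=\sum_{X\in E}\sum_{Z\in YE}N_{YX}^Z\,d(X)d(Z)\le d(Y)\vol(YE)$. Put $\deg\cC=\limsup_r\log v(r)/\log r$.

\begin{lmma}\label{growth}
Suppose that $d$ has polynomial growth on $\cC$.
\begin{enumerate}[(i)]
\item A subcategory of finite index is finitely generated and has the same growth, up to constant factors in $r$ and $v$. The same holds for a Morita equivalent category, if $d$ is defined on the whole Morita context.
\item If $\cC$ is graded by $\Gamma$, then $\Gamma$ is virtually nilpotent and the neutral component $\cC_e$ is finitely generated. If $\Gamma$ is infinite, then $\deg\cC_e\le\deg\cC-1$.
\end{enumerate}
\end{lmma}
\begin{proof}
(i) Let $F$ be a sum of coset representatives, one of which is $\one$. Let $S'$ be the part of $\bar F\ot S\ot F$ in the subcategory. By induction, the simple summands of $S^{\ot r}$ lie in $F\ot S'^{\ot r}$. So $S'$ generates the subcategory, and \eqref{sumset} compares the volumes. For a Morita equivalence given by $M$, apply \eqref{sumset} to $X\mapsto M\ot X\ot\bar M$.

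(ii) By Gromov's theorem, $\Gamma$ is virtually nilpotent. It has a subnormal series with finite or infinite cyclic quotients, so we may assume $\Gamma=\mathbb Z$. We use Milnor's doubling argument. Fix a simple $T$ of degree one, and put $T^{-n}=\bar T^{\ot n}$ and $c=2|T|$. Let $\cB_k$ be generated by the simple objects of degree zero and length at most $k$.

If $\cB_{k+c}\ne\cB_k$, choose a generator $Y$ of $\cB_{k+c}$ outside $\cB_k$. For $E$ in $\cB_k$, the set $E\cup YE$ has at least twice the volume of $E$. If this happened for all large $k$, we would get $v(Cn^2)\ge2^n$. Hence $\cB_{k+c}=\cB_k$ for some large $k$, and then $T^j\cB_kT^{-j}\subset\cB_k$ for all $j$. A degree zero word in simple summands of $S$ is contained in a product of objects $T^j(YT^{-\deg Y})T^{-j}$ with $Y\subset S$. Thus $\cC_e=\cB_k$. Finally, the translates of a ball of $\cC_e$ by $T,\dots,T^r$ are disjoint, and \eqref{sumset} gives the bound on the degree.
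\end{proof}

\subsection{Some useful results}
We shall use the following theorems.
\begin{enumerate}[(A)]
\item A finitely generated nilpotent group has $v(r)\asymp r^n$ for an integer $n$ \cite{Ba}. For a compact Lie group $K$, the category $\Rep K$ has $v(r)\asymp r^{\dim K}$ \cite{BV,DPR}.
\item A category with a unitary symmetric braiding and trivial twist is $\Rep K$ for a compact group $K$ \cite{DR}.
\item An object carries only finitely many structures of a connected Q-system, up to isomorphism \cite{IK}.
\item If $K$ is compact and connected with trivial centre, the group of unitary tensor autoequivalences of $\Rep K$ is $\mathrm{Out}(K)$ \cite{NT2}.
\item Let $(q_{ij})$ be a diagonal braiding on a finite dimensional space, with $q_{ii}>0$ and $q_{ii}\ne1$. Suppose that the ranks of its braided symmetrizers grow polynomially. Then $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type \cite[Theorem 21]{Ro}; see also \cite[Section 2]{AS}.
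\end{enumerate}

\section{An uncertainty principle and cocycles}\label{s3}

In this section and the next, $d$ is the intrinsic dimension of $\cC$ and $v(r)=O(r^N)$. A \emph{cocycle} for a unitary half-braiding $(V,\sigma)$ is a natural family $\xi_X:X\ot V\to X$ with
\begin{equation}\label{cocycle}
\xi_{X\ot Y}=1\ot\xi_Y+(\xi_X\ot1)(1\ot\sigma_Y).
\end{equation}
Note that $\|\xi_X\|\le|X|\,\|\xi_S\|$. The goal of this section is the following.

\begin{thm}\label{exist}
If $\cC$ has infinitely many simple objects, then some simple object of $\cZ_u(\cC)$ has an unbounded cocycle.
\end{thm}

For simple $W$, a \emph{$W$-function} is a natural family $f_X:X\ot W\to X$. Those with $\|f\|^2=\sum_Xd(X)\|f_X\|_2^2<\infty$ form a Hilbert space $\cH_W$. Put $(P_Yf)_X=(\tr_Y\ot\id)(f_{Y\ot X})$.

The ind-object $Z_W=\bigoplus_XX\ot W\ot\bar X$ carries the regular unitary half-braiding $c$ of \cite[Section 3.2]{NY1}; the middle factor plays no role in its construction. The Fourier transforms of the maps $d(X)^{1/2}f_X$ identify $\cH_W$ with $\Hom(Z_W,\one)$. Under this identification, $(f\ot1)c_Y$ corresponds to the family $f_{Y\ot X}$. Hence $\|P_Y\|\le1$ and $P_Y^*=P_{\bar Y}$. Also, $\nabla_Yf=(f\ot1)c_Y-1\ot f$ is a cocycle, and
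\[
\tr\big(\nabla_Yf(\nabla_Yf)^*\big)=2\operatorname{Re}\langle(1-P_Y)f,f\rangle .
\]
The linear bound for cocycles therefore gives, for simple $Y$,
\begin{equation}\label{poincare}
\operatorname{Re}\langle(1-P_Y)f,f\rangle\le d(S)\,|Y|^2\langle(1-P_S)f,f\rangle .
\end{equation}

\begin{ppsn}[Uncertainty principle]\label{UP}
Let $E_W\subset\cH_W$ be spaces of functions supported on $\{|X|\le r\}$. If $\langle(1-P_S)f,f\rangle\le\|f\|^2/(2d(S)s^2)$ on each $E_W$, then
\[
\sum_Wd(W)\dim E_W\le4\,v(r)/v(s).
\]
\end{ppsn}
\begin{proof}
Let $X,Y$ be simple, and let $1_X$ project onto the functions supported at $X$. Let $f$ run over a $\|\cdot\|_2$-orthonormal basis of $\Hom(X\ot W,X)$, and let $\alpha$ run over a maximal orthogonal family of isometries $X\to Y\ot X$. Then
\begin{align*}
d(Y)\sum_Wd(W)\Tr_{\cH_W}(1_XP_Y)&=\sum_{\alpha,W,f}d(W)\Tr\big(f(\alpha^*\ot1)(1\ot f^*)\alpha\big)\\
&=\sum_\alpha\|(\id\ot\Tr_X)(\alpha)\|^2 .
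\end{align*}
The second equality holds because the Fourier transforms of the maps $d(W)^{1/2}f$ resolve the identity of $\bar X\ot X$. The last sum is $d(X)^2$ if $Y=\one$, and zero otherwise.

Put $M=v(s)^{-1}\sum_{|Y|\le s}d(Y)^2P_Y$. The coefficient of $P_\one$ in $M^*M$ is $1/v(s)$. So the weighted trace of $M^*M$ over the ball of radius $r$ is $v(r)/v(s)$. By \eqref{poincare}, $\|Mf\|\ge\|f\|/2$ on each $E_W$, and the claim follows.
\end{proof}

\begin{ppsn}\label{kleiner}
Let $E_W$ be the space of $W$-functions with $P_Sf=f$ and $\|f_X\|=O(1+|X|)$. Then $\sum_Wd(W)\dim E_W<\infty$.
\end{ppsn}
\begin{proof}
Replace the $E_W$ by finite dimensional subspaces, almost all zero. It suffices to bound $D=\sum d(W)\dim E_W$ in terms of $N$ and $d(S)$. Let $Q_r(f)$ be the squared norm of the restriction of $f$ to the ball of radius $r$. For large $r$ these forms are definite, and $\Delta(r)=\prod_W\det(Q_r|_{E_W})^{d(W)/D}$ is increasing and $O(r^{N+2})$.

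Put $M=2^{3N+6}$ and choose $l$ with $4^l\ge2d(S)M^2$. For $r=2^j$, each of the inequalities
\[
\Delta(2r)\le M\Delta(r),\qquad v(2r)\le2^{3N(l+1)}v(2^{-l}r)
\]
fails on a set of $j$ of upper density at most $1/3$. Choose a large $r$ satisfying both. Since $Q_{2r}\ge Q_r$, we have $Q_{2r}\le M^2Q_r$ on subspaces of total weighted dimension at least $D/2$.

Let $\phi$ be the function of the length which is $1$ up to $r$, is $0$ from $2r$ on, and is linear in between. For $f$ in these subspaces, let $f_k$ be its part of length $k$. As $P_Sf=f$,
\[
\langle(1-P_S)\phi f,\phi f\rangle=\sum_k(\phi_{k+1}-\phi_k)^2\operatorname{Re}\langle P_Sf_k,f_{k+1}\rangle\le\frac{Q_{2r}(f)}{r^2}\le\frac{M^2}{r^2}\|\phi f\|^2 .
\]
Proposition \ref{UP} with $s=2^{-l}r$ gives $D\le8\cdot2^{3N(l+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Testing on balls shows that $0$ is in the spectrum of $1-P_S$ on $\cH_\one$. It is not an eigenvalue, since by \eqref{poincare} an eigenvector would be constant. Choose $f_n$ in the spectral subspace for $(0,1/n]$ with $\langle(1-P_S)f_n,f_n\rangle=1$. Then $\|(1-P_S)f_n\|\to0$.

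Take the ultrapower of every multiplicity space of $Z_\one$. This operation commutes with tensoring by objects of $\cC$. So it produces an ind-object $Z$ with a unitary half-braiding $\sigma$ and a cocycle $\xi=\lim\nabla f_n$. We have $\xi_S\ne0$ and $(\tr_S\ot\id)(\xi_S)=0$.

Let $Z'$ be the largest subobject of $Z$ on which $\xi$ vanishes. By \eqref{cocycle}, $\sigma_Y(Y\ot Z')\subset Z'\ot Y$. Equality holds because $\sigma_Y^{-1}$ is a Fourier transform of $\sigma_{\bar Y}$. Passing to the complement, we may assume $Z'=0$. Then $t\mapsto\xi(1\ot t)$ embeds $\Hom(W,Z)$ in the space $E_W$ of Proposition \ref{kleiner}. Hence $Z$ is finite.

Restrict $\xi$ to a simple summand of $Z$ in $\cZ_u(\cC)$ on which it is nonzero. The cross terms coming from \eqref{cocycle} have trace zero, so $\tr(\xi_{S^{\ot n}}\xi_{S^{\ot n}}^*)=n\tr(\xi_S\xi_S^*)$. Thus $\xi$ is unbounded.
\end{proof}

\section{The undeformed case}\label{s4}

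Call a category \emph{elementary} if it is graded by a finitely generated virtually nilpotent group $\Gamma$, and its neutral component contains some $\Rep K$ with finite index. Here $K$ is a compact connected Lie group with trivial centre, possibly trivial. Such a category $\Rep K$ has no proper subcategory of finite index and no nontrivial grading.

\begin{thm}\label{kac}
If the intrinsic dimension has polynomial growth, then $\cC$ is Morita equivalent to an elementary category. An elementary category has a subcategory $\Rep K\boxtimes\Hilb_\Lambda^\omega$ of finite index, where the grading identifies $\Lambda$ with a torsion-free nilpotent normal subgroup of finite index in $\Gamma$.
\end{thm}

\begin{lmma}\label{symm}
Let $(V,\sigma)\in\cZ_u(\cC)$ be simple, with an unbounded cocycle $\xi$.
\begin{enumerate}[(i)]
\item For each nonzero morphism $t:U\to V$ in $\cC$, the family $\xi_X(1\ot t)$ is unbounded.
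\item For $(W,\tau)\in\cZ_u(\cC)$, we have $\tau_V\sigma_W=1$, and $\xi_W$ is a morphism in $\cZ_u(\cC)$.
\item The twist of $V$ is $1$.
\end{enumerate}
\end{lmma}
\begin{proof}
(i) By \eqref{cocycle}, the largest subobject on which $\xi$ is bounded is invariant under $\sigma$. So it is zero.

(ii) Naturality of $\tau$ and of $\xi$ gives
\[
\tau_X(\xi_X\ot1)=(1\ot\xi_X)(\tau_X\ot1)(1\ot\tau_V),\qquad \tau_X\xi_{X\ot W}=\xi_{W\ot X}(\tau_X\ot1).
\]
Expand the second identity by \eqref{cocycle} and insert the first. We get
\[
\tau_X(\xi_X\ot1)\big(1\ot(\sigma_W-\tau_V^{-1})\big)=(\xi_W\ot1)(1\ot\sigma_X)(\tau_X\ot1)-\tau_X(1\ot\xi_W).
\]
The right side is bounded in $X$, so $\sigma_W=\tau_V^{-1}$ by (i). Then the right side vanishes, which is the second assertion.

(iii) By (ii), the twist is $\pm1$. The half-braiding $\left(\begin{smallmatrix}1&\xi\\0&\sigma\end{smallmatrix}\right)$ on $\one\oplus V$ is an extension of $V$ by $\one$ in $\cZ(\cC)$. If $V$ had twist $-1$, the twist of this extension would split it. Then $\xi$ would be bounded.
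\end{proof}

\begin{ppsn}\label{dich}
Suppose that $\cC$ has infinitely many simple objects. After a Morita equivalence, one of the following holds.
\begin{enumerate}[(a)]
\item $\cC$ is graded by an infinite group.
\item There are subcategories $\cC\supset\cC'\supset\cC''$, each the neutral component of a finite grading of its predecessor, with $\cC''\cong\cD\boxtimes\Rep K$. Here $K\ne1$ is a compact connected Lie group with trivial centre.
\end{enumerate}
\end{ppsn}
\begin{proof}
\emph{Step 1: a connected group.} Take $V$ and $\xi$ from Theorem \ref{exist}. Let $\mathcal T\subset\cZ_u(\cC)$ and $\cS\subset\cC$ be the subcategories generated by $V$. The braiding of $\mathcal T$ is natural in one variable for all morphisms of $\cC$. It is symmetric by Lemma \ref{symm}, so it is natural in both variables and extends to $\cS$. By (B) and Tannaka duality, $\cS=\Rep K$ and $\mathcal T=\Rep G$ for compact groups $K\subset G\subset U(V)$. On $\cS$, the identity \eqref{cocycle} is the Leibniz rule. Hence $\xi_W(w\ot v)=\rho(v)w$ for a $K$-equivariant map $\rho:V\to\mathfrak k_{\mathbb C}$.

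Let $Q=C(K/K^\circ)\in\cS$. Then $\xi_Q=0$, so $\xi_M$ is a bimodule map for each $Q$-bimodule $M$. Thus $\xi$ defines an unbounded cocycle for $V\ot Q\in\cZ_u({}_Q\cC_Q)$. This object generates $\Rep K^\circ$ in ${}_Q\cC_Q$. Passing to ${}_Q\cC_Q$ and to a suitable simple summand, we may assume that $K$ is connected.

\emph{Step 2: the Lie algebra.} For $X\in\cC$, let $\cR_X$ be the part of the algebra $\bar X\ot X$ lying in $\cS$. It is a finite dimensional $C^*$-algebra with an action of $K$, and $\cR_X^K=\End(X)$. It is spanned by symbols $[T,w]$, where $W\in\cS$, $T:X\ot W\to X$ and $w\in W$. The product is
\[
[T,w][T',w']=[T(T'\ot1),w'\ot w].
\]
Put $\iota_X(v)=[\xi_X,v]$. The identity $\xi_X(T\ot1)=T\xi_{X\ot W}$ and \eqref{cocycle} give
\begin{equation}\label{inner}
\iota_X(v)y-y\,\iota_X(v)=\rho(v)\cdot y\qquad(y\in\cR_X).
\end{equation}
For simple $X$, the connected group $K$ acts ergodically, so $\cR_X$ is a full matrix algebra.

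By Lemma \ref{symm}(ii), $\xi_V$ is $G$-equivariant. Hence $\ker\rho$ is $G$-invariant, and $\rho$ is zero or injective. Suppose $\rho=0$. By \eqref{inner}, $\iota_X(v)$ is a scalar for simple $X$, so $\xi$ vanishes on the complement of $V^K$. Lemma \ref{symm}(i) shows that $V$ is a multiple of $\one$. For simple $X$, the pair $(\sigma_X,\xi_X)$ is then an affine isometry of a finite dimensional Hilbert space. These isometries define a grading by an unbounded group, and (a) holds.

Suppose that $\rho$ is injective. Then $V$ is an ideal of $\mathfrak k_{\mathbb C}$ on which $K$ acts faithfully. So $K$ has trivial centre and $V=\mathfrak k_{\mathbb C}$. The compact group $G$ preserves the bracket, so $K$ is normal of finite index in $G$.

\emph{Step 3: splitting.} The objects of $\Rep(G/K)\subset\mathcal T$ are half-braidings on multiples of $\one$. They define a finite grading of $\cC$, whose neutral component $\cC'$ contains $\cS$. For $W,W'\in\mathcal T$, the space $\Hom_K(W,W')$ belongs to $\Rep(G/K)$. So all morphisms of $\cS$ respect the half-braidings restricted to $\cC'$, and $\cS$ lifts to $\cZ_u(\cC')$. For $X,Y\in\cC'$, the formulas
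\[
[T,w]\mapsto[(T\ot1)(1\ot\sigma^W_Y),w],\qquad[T,w]\mapsto[1\ot T,w]
\]
then define unital homomorphisms of $\cR_X$ and $\cR_Y$ into $\cR_{X\ot Y}$. Their ranges commute, by naturality of $\sigma^W$. By \eqref{cocycle}, $\iota_{X\ot Y}=\iota_X+\iota_Y$.

By \eqref{inner}, $\iota_X$ is a Lie homomorphism. It integrates to a homomorphism $U_X$ from the universal cover $\widetilde K$ to $\cR_X^\times$, which implements the action of $K$. The centre of $\widetilde K$ is mapped into $\cR_X^K=\End(X)$, naturally and multiplicatively in $X$. This is a finite grading of $\cC'$. Its neutral component $\cC''$ contains $\cS$ and $\cD=\{X\in\cC':\xi_X=0\}$. By \eqref{cocycle} and naturality with respect to $\bar R$, the class $\cD$ is a subcategory.

If $X\in\cC''$ is simple, then $\cR_X=\End_{\mathbb C}(W)$ for some $W\in\Rep K$. The average of $U_{X\ot\bar W}$ over $\widetilde K$ is a nonzero idempotent in $\End(X\ot\bar W)$, and its range lies in $\cD$. So $\cD$ and $\cS$ generate $\cC''$. The half-braidings give a tensor functor $\cD\boxtimes\cS\to\cC''$. It is fully faithful because $\cD\cap\cS$ is trivial. Thus (b) holds.
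\end{proof}

\begin{lmma}\label{ext}
If $\cC$ has polynomial growth and has a grading with elementary neutral component $\cB$, then $\cC$ is elementary.
\end{lmma}
\begin{proof}
Write $\cB=\bigoplus_{\gamma\in\Gamma}\cB_\gamma$, with $\cK=\Rep K$ of finite index in $\cB_e$. Dividing by the largest finite normal subgroup, we may assume that $\Gamma$ has no nontrivial finite normal subgroup. The group $\Gamma$ acts on the cosets $\cB_eX$ of simple objects of $\cC$. The stabilizer of $\cB_eX$ is the finite set $\Gamma_X$ of degrees occurring in $X\ot\bar X$.

Let $\mathcal A\subset\cB$ be a subcategory of finite index containing $X\ot\bar X$. Then $\{Y\in\cB:X\ot Y\ot\bar X\in\mathcal A\}$ is a subcategory of finite index; if $F$ serves for $\mathcal A$, then $\bar X\ot F\ot X$ serves for it. It therefore contains $\cK$. As $\Gamma$ is residually finite, all degrees occurring in $X\cK\bar X$ lie in $\Gamma_X$. Hence only finitely many degrees occur in $X\cB_e\bar X$.

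Every conjugate of $\Gamma_X$ is $\Gamma_{X'}$ for some $X'$ in the same component of $\cC$ as $X$. Then $X'\subset X\ot Y$ with $Y\in\cB$ simple, so $X'\ot\bar X'$ lies in $X\cB_e\bar X$. Thus the conjugates of $\Gamma_X$ form a finite normal set of torsion elements. By Dicman's lemma they generate a finite group, so $\Gamma_X$ is trivial.

The neutral component of the universal grading of $\cC$ therefore lies between $\cK$ and $\cB_e$. The grading group is virtually nilpotent by Lemma \ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kac}]
We use induction on the integer part of $\deg\cC$. Fusion categories are elementary. In the two cases of Proposition \ref{dich}, the category $\cC_e$, respectively $\cD$, is finitely generated and has degree at most $\deg\cC-1$. By induction, it becomes elementary on passing to bimodules over one of its Q-systems. Pass to bimodules in all of $\cC$, which preserves the gradings, and apply Lemma \ref{ext} once or twice.

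Now let $\cC$ be elementary, with $\cK=\Rep K\subset\cC_e$. For simple $X$, the part of $\bar X\ot X$ in $\cK$ is $\End_{\mathbb C}(W_X)$ for an irreducible representation $W_X$ of $\widetilde K$. The module category $X\cK$ is thus the category of representations of $\widetilde K$ with a given central character. On it, $d(X')$ is proportional to $\dim W_{X'}$. So every component $\cC_\gamma$ contains a simple $X$ with $\dim W_X\le n$, where $n$ depends only on $K$.

Fix $F$ such that $Y\ot F$ has a summand in $\cK$ for every simple $Y\in\cC_e$. Let $Y\subset\bar X\ot X$, and let $U\subset Y\ot F$ be a simple object of $\cK$. Then $X\ot U$ and $X\ot F$ share a simple summand $X'$, so
\[
\dim U\le\dim W_X\,\dim W_{X'}\le n^2d(F).
\]
Hence $Y$ lies in a finite set independent of $\gamma$. Its multiplicity in $\bar X\ot X$ is at most $d(Y)$. By (C), only finitely many Q-systems $\bar X\ot X$ arise. If $X$ and $X'$ give isomorphic Q-systems, then $X'\cong g\ot X$ with $g$ invertible. So the degrees of the invertible objects form a subgroup of finite index in $\Gamma$. Only finitely many invertible objects have trivial degree.

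Conjugation by an invertible object preserves $\cK$, the smallest subcategory of finite index in $\cC_e$. By (D), a torsion-free nilpotent group $\Lambda$ of invertible objects, of finite index, acts trivially on $\cK$. We may take its image in $\Gamma$ to be normal. Each $g\in\Lambda$ has a unitary half-braiding with $\cK$, which is unique because $K$ has trivial centre. By uniqueness, these define a tensor functor $\cK\boxtimes\Hilb_\Lambda^\omega\to\cC$. It is fully faithful, and its image has finite index.
\end{proof}

\section{Infinitesimal reconstruction}\label{s5}

We return to the hypotheses of Theorem \ref{main} and suppress $\Pi$ from the notation. From now on $d$, $\Tr$ and $\|\cdot\|_2$ refer to $\cP$, and $d_0$ is the intrinsic dimension of $\cC$. For $X\in\cC$ there is a unique positive invertible $a_X\in\End_\cP(X)$ such that the standard solutions of $\cC$ satisfy
\[
\bar R^*(T\ot1)\bar R=\Tr(a_XT),\qquad R^*(1\ot T)R=\Tr(a_X^{-1}T).
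\]
It is natural for morphisms of $\cC$, and $a_{X\ot Y}=a_X\ot a_Y$ \cite[Section 4]{NY2}. We call these functionals the right and left traces. They agree on $\cC$.

We replace $\cP$ by the category generated by $\cC$ and the morphisms $a_X$, together with its subobjects. This keeps $d$ and connectedness. Now $a$ is natural on $\cP$, so $h=\log a$ is a real grading of $\cP$. The intrinsic dimension of $\cP$ has polynomial growth.

For $(V,\sigma)\in\cZ(\cP)$, a family $\xi_X:X\to V\ot X$ is \emph{skew-primitive} if it is natural for morphisms of $\cC$ and
\begin{equation}\label{skew}
\xi_{X\ot Y}=\xi_X\ot1+(\sigma_X\ot1)(1\ot\xi_Y).
\end{equation}
The goal of this section is the following.

\begin{thm}\label{full}
There are $V\in\cZ(\cP)$ and a skew-primitive family $\xi$ such that, for all $X,Y\in\cC$,
\[
\Hom_\cC(X,Y)=\{T\in\Hom_\cP(X,Y):\xi_YT=(1\ot T)\xi_X\}.
\]
\end{thm}

\subsection{A martingale estimate}
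Let $\varphi=\Tr(a\,\cdot)/d_0(X)$, a tracial state on $\End_\cP(X)$.

\begin{lmma}\label{mart}
For $X\in\cC$ and $T\in\End_\cP(X)$, the $L^2(\varphi)$-distance from $1\ot T$ to $\End_\cC(S^{\ot n}\ot X)$ tends to zero. Consequently, if $\cC\subset\widehat\cC\subset\cP$ is an intermediate $C^*$-tensor category on which the left and right traces agree, then $\widehat\cC=\cC$.
\end{lmma}
\begin{proof}
Let $\mathbb E$ be the $\varphi$-preserving expectation onto the morphisms of $\cC$. Right partial traces preserve $\cC$. So $\mathbb E$ commutes with them and with $T\mapsto T\ot1$. Therefore the elements $D_k=(1-\mathbb E)(1_{S^{\ot(k-1)}}\ot h_S)$ are orthogonal in $\End_\cP(S^{\ot n})$, and their sum is $(1-\mathbb E)h_{S^{\ot n}}$.

On a simple $Y\in\cC$, the operator $\log d_0(Y)-h_Y$ is positive. It exceeds $t$ with $\varphi$-probability at most $d(Y)e^{-t}$. Polynomial growth thus gives $\sum_{k\le n}\varphi(D_k^2)=O(\log^2n)$. The distances in the statement decrease with $n$, so the first claim holds for $T=h_S$. It is stable under sums, products, adjoints and tensoring with identities. Hence it holds for all $T$.

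If the two traces agree on $\widehat\cC$, left partial traces show that $\mathbb E(1\ot T)=1\ot\mathbb E(T)$ for $T$ in $\widehat\cC$. The distance is then independent of $n$, so it is zero.
\end{proof}

\subsection{The flag algebra}
For $P\in\cP$, put $I(P)=\bigoplus_XX\ot\Hom_\cP(X,P)$, the algebraic sum over the simple objects of $\cC$. Give it the inner product $\varphi(T^*T')$. Then $\Hom_\cC(X,I(P))=\Hom_\cP(X,P)$, and $I$ is a $*$-functor. Frobenius reciprocity gives unitaries $I(P\ot X)\cong I(P)\ot X$ for $X\in\cC$.

Put $\cO=I(\one)$, and let $\varepsilon:\cO\to\one$ be the counit. Each $T\in\Hom_\cP(X,Y)$ is $(\varepsilon\ot1)\widehat T$ for a unique $\cC$-morphism $\widehat T:X\to\cO\ot Y$. The tensor product and conjugation of morphisms $X\to\one$ make $\cO$ a $*$-algebra with product $m$, and $\varepsilon$ is a character. Put $\m=\ker\varepsilon$, a $\cP$-subobject of $\cO$.

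The component of $m$ in $\one\subset\cO$ pairs each $T$ positively with its conjugate. So $WW^*$ and $W^*W$ contain $\one$ for every nonzero $\cC$-subobject $W$. Also, $A\cdot A^\perp\subset A^\perp$ for every $*$-subalgebra $A$. Subalgebras will always be unital $\cC$-subobjects. A finite $*$-subalgebra is a connected Q-system \cite{JP}, and hence is trivial by connectedness.

The maps $\beta_X=\widehat{1_X\ot\varepsilon}:X\ot\cO\to\cO\ot X$ form a half-braiding for $\cC$. It respects $m$ and $\varepsilon$, and it satisfies
\begin{equation}\label{beta}
m\beta_\cO=m,\qquad\widehat{1_X\ot T}=(\beta_X\ot1)(1\ot\widehat T).
\end{equation}
Each of these identities is checked by applying $\varepsilon$.

A \emph{matrix} from $P$ to $P'$ is a $\cP$-morphism $y:P\to\cO\ot P'$. Its \emph{entries} form the smallest $U\subset\cO$ such that $y$ maps into $U\ot P'$. Put
\[
y'\cdot y=(m\ot1)(1\ot y')y,\qquad\pi(y)=(m\ot1)(1\ot y):\cO\ot P\to\cO\ot P'.
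\]
Morphisms of $\cP$ are regarded as constant matrices. The map $T\mapsto\pi(\widehat T)=I(T)$ is a $*$-functor which commutes with tensoring on the right and is constant on $\cC$. Every matrix has the form $(\widehat T\ot1)\cdot y_0$ with $y_0$ constant, so $\pi(y)$ is bounded.

For a finite $\cP$-subobject $U\subset\cO$, let $x_U:\one\to\cO\ot\bar U$ be the Fourier transform of the inclusion. By semisimplicity we have the following factorization.
\begin{equation}\label{factor}
\parbox{.85\textwidth}{A matrix with entries in $U\cO$ has the form $g\cdot(x_U\ot1)$. If its entries lie in $U\m$, then $g$ can be chosen with entries in $\m$.}
\end{equation}

A subscript $r$ will denote the part of a $\cC$-object of length at most $r$. Let $p_r$ project onto $\cO_r$, and put $b(r)=d(\cO_r)\le v(r)$. For each fixed $k$, polynomial growth gives a sequence $r\to\infty$ with
\[
b(r+k)-b(r-k)=O(b(r)/r).
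\]
All asymptotic statements below refer to such a sequence, with $k$ large enough for the finitely many objects involved.

\begin{lmma}\label{small}
If $y$ has entries in $\m$, then $\|\pi(y)(p_r\ot1)\|_2^2=O(b(r)/r)$. Moreover, $d(I(P)_r)=d(P)b(r)+o(b(r))$ for $P\in\cP$.
\end{lmma}
\begin{proof}
Let $X=S^{\ot n}$ and $\tau=\Tr((p_r\ot1)\,\cdot)$. The subobject $(\cO\ot X)_r$ lies between $\cO_{r-n}\ot X$ and $\cO_{r+n}\ot X$. So for a projection $e\in\End_\cP(X)$,
\begin{equation}\label{rank}
\tau(\pi(\widehat e))=d(I(eX)_r)+O(b(r)/r).
\end{equation}
Let $e_t$ be the spectral projections of $h_X$. The objects $e_tX$ and $e_{-t}X$ are conjugate, and $d(I(P)_r)=d(I(\bar P)_r)$. Hence $\tau(1\ot h_X)=0$ and $\tau(\pi(\widehat h_X))=O(b(r)/r)$. Since $I$ commutes with right partial traces, we also have $\tau\big((1\ot a_X)\pi(\widehat{a}_X)^{-1}\big)=\tau(1)$. Combining these three facts gives
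\[
\sum_{s,t}\big(\mathrm e^{s-t}-1-(s-t)\big)\,\|\pi(\widehat e_t)(p_r\ot e_s)\|_2^2=O(b(r)/r).
\]
The coefficients are positive for $s\ne t$. This proves the first claim for $y=\widehat h_X-h_X$.

The entries of the matrices $\widehat h_X$ generate $\cO$, because $\cC$ and $h$ generate $\cP$. So the entries of the matrices $\widehat h_X-h_X$ generate $\m$ as a right ideal. The first claim now follows from \eqref{factor}. Apply it to $\widehat e-e$ and use \eqref{rank} to get the second.
\end{proof}

\subsection{A sum-set inequality}
The estimate \eqref{sumset} concerns sets of simple objects. We need it for subobjects of $\cO$, measured by $d$, although the unitary structure of $\cO$ is adapted to $d_0$. This is the only place where connectedness enters.

\begin{ppsn}\label{kneser}
If $W,U\subset\cO$ are nonzero finite $\cC$-subobjects, then $d(WU)\ge d(W)$.
\end{ppsn}

We first prove a form of the scaling theorems of King \cite{Ki} and Gurvits \cite{Gu}. Semistability is used for a related purpose in \cite{Bar}. Given $f:W\ot U\to M$ in $\cP$ and a subobject $T\subset Y\ot W$, write $TU$ for the image of $T\ot U$ in $Y\ot M$. The \emph{slope} of $T$ is $d(TU)/d(T)$.

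\begin{lmma}\label{scale}
If $\mu$ is the least slope of a nonzero subobject of $W$, then $d(TU)\ge\mu\,d(T)$ for all $Y\in\cP$ and $T\subset Y\ot W$.
\end{lmma}
\begin{proof}
If $W'$ has slope $\mu$, then all slopes for $(W/W')\ot U\to M/W'U$ are at least $\mu$. The inequality for $W$ follows from those for $W'$ and $W/W'$. So we may assume that $W$ is the only minimizer and that $M=WU\neq0$.

For positive invertible $g\in\End(W)$, put
\[
F(g)=\Tr\log\big(f(g\ot1)f^*\big)-\mu\Tr\log g .
\]
This function is invariant under scalar multiplication. By compactness, there are $c,\epsilon>0$ such that, for every projection $p\ne0,1$, we have $f(p\ot1)f^*\ge c$ on a subobject of dimension at least $\mu\Tr p+\epsilon$. Apply this to the spectral projections of $g$ and integrate. We get $F(g)\ge\epsilon\log(\|g\|\|g^{-1}\|)-C$, so $F$ attains its minimum.

After changing $f$ by automorphisms of $W$ and $M$, the critical point equations read $ff^*=1$ and $(\id\ot\Tr_U)(f^*f)=\mu$. If $p$ projects onto $T$, then
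\[
\mu\,d(T)=\|(1\ot f)(p\ot1)\|_2^2\le d(TU).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{kneser}]
Let $f$ be the multiplication map, and let $\mu$ be the least slope of a nonzero $\cP$-subobject of $W$. A sum of minimizers is a minimizer. Let $W'$ be the largest one, with projection $e$. We claim that $e$ belongs to $\cC$.

We may assume $W'\ne W$. The least slope $\mu'$ for $W/W'$ exceeds $\mu$. By Lemma \ref{scale}, every finite $T\subset\cO\ot W$ satisfies
\[
d(TU)\ge\mu\,d(T)+(\mu'-\mu)\,d\big(T/(T\cap(\cO\ot W'))\big).
\]
Take $T=I(W')_r$. As $f$ belongs to $\cC$, we have $TU\subset I(W'U)_{r+k}$. So $d(TU)\le\mu\,d(T)+o(b(r))$ by Lemma \ref{small}. Therefore $T\cap(\cO\ot W')$ has codimension $o(b(r))$ both in $T$ and in $\cO_{r+k}\ot W'$. Hence $\pi(\widehat e-e)$ has rank $o(b(r))$ on $\cO_{r-k}\ot W$.

The Fourier transform of this operator is defined on $\cO_{r-k}$ and also has rank $o(b(r))$. For large $r$ it has a nonzero kernel $P$. The $*$-algebra $A$ generated by the entries of $\widehat e$ acts on $P$, by right multiplication, through $\varepsilon$. If $X\subset A$ is simple and $|X|>2r$, then $\cO_rX$ is orthogonal to $\cO_r$. This forces $\varepsilon|_X=0$, which is impossible for a nonzero $\cC$-subobject. So $A$ is finite, hence trivial. This proves the claim.

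Thus $W'U$ is a $\cC$-subobject. It is nonzero because $\one\subset UU^*$. Hence $\cO_{r-k}\subset\cO_rW'U$. Apply Lemma \ref{scale} to the kernel of the multiplication map $\cO_r\ot W'\to\cO_rW'$. Since $\cO_r\ot W'$ has slope exactly $\mu$, we obtain
\[
b(r-k)\le d(\cO_rW'U)\le\mu\,d(\cO_rW')\le\mu\,b(r+k).
\]
Therefore $\mu\ge1$.
\end{proof}

\begin{crlre}\label{fg}
Let $\chi$ be a real grading of $\cP$. The algebra generated by the entries of all $\widehat\chi_X$ is finitely generated and invariant under $\beta$. In particular, $\cO$ is finitely generated.
\end{crlre}
\begin{proof}
Let $A_n$ be generated by the entries of $\widehat\chi_{S^{\ot n}}$. These are increasing $*$-subalgebras, and $\beta_S(S\ot A_n)\subset A_{n+1}\ot S$ by \eqref{beta}. If $A_n=A_{n+1}$, this algebra is invariant under $\beta$ and contains every $A_j$.

Otherwise, each $A_{n+1}\cap A_n^\perp$ contains a nonzero $\cC$-subobject $U_n$ of length at most $2n+2$. Put $W_1=\one$ and $W_{n+1}=W_n+W_nU_n\subset A_{n+1}$. The sum is direct, so $d(W_{n+1})\ge2d(W_n)$ by Proposition \ref{kneser}. But $W_n$ has length $O(n^2)$, which contradicts polynomial growth.
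\end{proof}

\subsection{The tangent space}
Put $V=\m/\m^2$, which is finite by Corollary \ref{fg}. The maps $\beta_X$ induce isomorphisms $\sigma_X:X\ot V\to V\ot X$. Let $D:\cO\to V$ be the quotient map which kills $\one$ and $\m^2$. For $T\in\Hom_\cP(X,Y)$, put $\partial T=(D\ot1)\widehat T$. Then $\partial$ vanishes on $\cC$, and
\begin{equation}\label{rules}
\begin{gath}[t]{}\end{gath}
\end{equation}
\vspace{-3em}
\begin{align*}
\partial(T'T)&=(\partial T')T+(1\ot T')\partial T,\\
\partial(T\ot1)&=\partial T\ot1,\qquad\partial(1_X\ot T)=(\sigma_X\ot1)(1\ot\partial T).
\end{align*}
The maps $\partial T$ with $T:X\to\one$ cover $V$. Applying $\partial$ to $(T'\ot1)(1\ot T)=(1\ot T)(T'\ot1)$ therefore shows that $\sigma$ is natural on $\cP$. So $V\in\cZ(\cP)$.

The pair $(V,\partial)$ is universal. Indeed, let $\partial'$ have values in a central object $V'$, vanish on $\cC$ and satisfy \eqref{rules}. Its values on the morphisms $X\to\one$ define an $\varepsilon$-derivation $\cO\to V'$. So $\partial'=(t\ot1)\partial$ for a unique central morphism $t:V\to V'$.

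Let $V^\sharp$ be the dual of $(V,(\sigma^*)^{-1})$. The Fourier transform of $T\mapsto(\partial T^*)^*$ satisfies \eqref{rules}, with values in $V^\sharp$. This operation is involutive, so universality gives an isomorphism $V\cong V^\sharp$ which matches the two derivations. In particular, $\widehat\cC=\ker\partial$ is a $C^*$-tensor category between $\cC$ and $\cP$.

\begin{lmma}\label{tangent}
The family $\xi_X=\partial h_X$ is skew-primitive, and the following hold.
\begin{enumerate}[(i)]
\item $h_V$ is invertible, and $\xi_YT-(1\ot T)\xi_X=(h_V\ot1)\partial T$.
\item The twist of $V$ is $\exp(-h_V)$.
\item The image of the braided symmetrizer on $V^{\ot n}$ has polynomially bounded dimension.
\end{enumerate}
\end{lmma}
\begin{proof}
The identity \eqref{skew} follows from \eqref{rules}.

(i) Let $\partial_0$ be the component of $\partial$ in $\ker h_V$, and let $e$ be a spectral projection of some $h_X$. Then $\partial_0e$ commutes with $e$. Together with $e=e^2$, this gives $\partial_0e=0$. These projections generate $\cP$ over $\cC$, so $\partial_0=0$ and $\ker h_V=0$. For the formula, apply $\partial$ to $Th_X=h_YT$.

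(ii) For $T:X\to\one$, the standard solutions of $\cC$ satisfy $(1\ot T)R=(T\ot1)\bar R$, because $a$ is natural. Applying $\partial$ gives
\[
\sigma_{\bar X}(1\ot\partial T)R=(\partial T\ot1)\bar R .
\]
In terms of the standard solutions of $\cP$, this says $\sigma_{\bar V}R_V=(a_V\ot1)\bar R_V$. That is the claim.

(iii) The product $m$ belongs to $\cC$, so $\xi_\cO$ is a twisted derivation. It maps $\m^n$ into $V\ot\m^{n-1}$. By (i) with $T=\varepsilon$, it induces $-h_V$ on $\m/\m^2$. Applying it $n$ times gives a composite $V^{\ot n}\to\m^n/\m^{n+1}\to V^{\ot n}$. By \eqref{skew}, this composite is the symmetrizer followed by $(-h_V)^{\ot n}$. Finally, $d(\m^n/\m^{n+1})\le b(Cn)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
By Lemma \ref{tangent}(i), we must show that $\widehat\cC=\cC$. Suppose not. For a simple object $Y$ of $\widehat\cC$, put $\chi_Y=\log(\Tr a_Y/\Tr a_Y^{-1})$. Taking partial traces one factor at a time shows that $\chi$ is a real grading of $\widehat\cC$. It is nonzero by Lemma \ref{mart}. It commutes with $h$, so it is a real grading of $\cP$, and $\partial\chi=0$.

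Let $A$ be the algebra given by Corollary \ref{fg} for $\chi$, and put $J=(A\cap\m)\cO$. By \eqref{beta}, $J$ is a two-sided ideal. Since $A$ is finitely generated, $J=U\cO$ for a nonzero finite $U$. Put $x=x_U$.

\emph{Step 1: $J=\m U+U\m$.} Let $\cO'$ be the part of $\cO$ of nonzero $\chi$-degree. For $T:X\to\one$ we have $T\chi_X=0$. This gives $\widehat T\cdot\widehat\chi_X=0$, so $\widehat T\chi_X$ has entries in $J$. Hence $\cO'\subset J$. It also gives $(\partial T)\chi_X=0$, so $V$ has $\chi$-degree zero and $\cO'\subset\m^2$. Comparing degrees, we get $\cO'\subset\m J+J\m$.

Let $e$ be a spectral projection of $\chi_X$. The idempotents $\widehat e$ and $e$ commute modulo $\cO'$. So $(\widehat e-e)^3\equiv\widehat e-e$ modulo $\m J+J\m$. The cube has entries in $J\m$, and the entries of the matrices $\widehat e-e$ generate $J$. Thus $J=\m J+J\m=\m U+U\m$.

\emph{Step 2: $\pi(x)$ is bounded below by $C^{-r}$ on $\cO_r$.} Choose a spectral projection $e_0$ of $\chi_S$ with $\lambda=\Tr(a^{-1}e_0)/\Tr(ae_0)>1$, and put $e=e_0^{\ot n}$. For a matrix $y$, put $\beta(y)=(\beta_S\ot1)(1\ot y)$. This operation is multiplicative. By \eqref{beta}, $\|\pi(\beta^j(y))\|$ is bounded in $j$ for each fixed $y$.

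The matrices $\beta(x)$ and $\widehat e_0-e_0$ have entries in $J$, so they factor through $x\ot1$ by \eqref{factor}. By induction, $\beta^j(\widehat e_0-e_0)=g_j\cdot(x\ot1)$ with $\|\pi(g_j)\|\le C^{j+1}$. Let $\zeta:P\to\cO_r$ be an isometry, with $P$ simple in $\cP$. Telescoping the product $e$ gives
\[
\|\pi(\widehat e-e)(\zeta\ot1)\|\le C_1^n\,\|\pi(x)\zeta\| .
\]
Suppose that the right side is at most $1/2$. The compression of $\pi(\widehat e)$ to $\cO_r\ot S^{\ot n}$ is a positive morphism of $\cC$, so its left and right traces agree. The left trace is at least $\frac12\Tr(a_P^{-1})\Tr(a^{-1}e)$. The right trace is $d_0(\cO_r)\Tr(ae)$. Hence $\lambda^n\le2d_0(\cO_r)^2\le C_2^r$. This fails when $n$ is a large multiple of $r$, which proves the lower bound.

\emph{Step 3: comparison of volumes.} Regard the inclusion $u:U\to\cO$ as a matrix from $U$ to $\one$. By Step 1 and \eqref{factor}, there are matrices $s,y$ with entries in $\m$ such that
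\begin{equation}\label{naka}
u\cdot(1-s)=y\cdot(x\ot1).
\end{equation}
Give $\cO\ot U$ a second inner product, by pulling back along $\pi(x\ot1)$. Since $(x\ot1)\cdot s$ has entries in $J$, the operator $\pi(s)$ is bounded for it. Consider
\[
A_z=1-z\pi(s):\cO_r\ot U\to\cO_{r+k}\ot U .
\]
Let $L_1(z)$ and $L_2(z)$ be the values of $\Tr\log|A_z|$ for the first and second inner products.

By Step 2, the two norms differ on $\cO_{r+k}\ot U$ by a factor $\exp(O(r))$. If $A_z$ is injective, its domain and its range both have codimension $O(b(r)/r)$ in this object. Eigenvalue interlacing on each multiplicity space then gives
\begin{equation}\label{volumes}
|L_1(z)-L_2(z)|\le Cb(r).
\end{equation}

Let $w$ be the restriction of $\pi(u)$ to $\cO_{r+k}\ot U$, with the second inner product on its domain. It is the Fourier transform of an isometry. So $\|w\|_2^2=b(r+k)$ and $\|w\|^2\le d(U)$. Hence $w^*w\ge1/(2d(U))$ on a subobject of dimension at least $b(r)/(2d(U))$. On the other hand, $\|wA_1\|_2^2=O(b(r)/r)$ by \eqref{naka} and Lemma \ref{small}.

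Fix a small $\eta>0$. It follows that, for large $r$ and the second inner product, $A_1$ has norm at most $\eta$ on a subobject of dimension at least $b(r)/(4d(U))$. Thus
\[
L_2(z)\le\Big(\frac{\log\eta}{4d(U)}+C\Big)b(r)\qquad(|z-1|=\eta),
\]
where $C$ does not depend on $\eta$.

Let $\lambda_i$ be the eigenvalues of the compression of $\pi(s)$ to $\cO_r\ot U$ for the first inner product. We count them with the weights given by $\Tr$. Then $L_1(z)\ge\sum_i\log|1-z\lambda_i|$, and $\sum_i|\lambda_i|^2=O(b(r)/r)$ by Lemma \ref{small}. The mean of $\log|1-z\lambda|$ over the circle $|z-1|=\eta$ is
\[
\log\max(|1-\lambda|,\eta|\lambda|)\ge-C_\eta|\lambda| .
\]
So the mean of $L_1$ over this circle is at least $-o(b(r))$. For small $\eta$, this contradicts \eqref{volumes}.
\end{proof}

\section{The quantized enveloping algebra}\label{s6}

It remains to identify $V$ and $\xi$. We begin with a theorem of Lie--Kolchin type.

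\begin{lmma}\label{LK}
Let $\cB$ be finitely generated, with a subcategory $\mathcal E=\Rep K\boxtimes\Hilb_\Lambda^\omega$ of finite index as in Theorem \ref{kac}. Suppose that every homomorphism $\Lambda\to\mathbb R$ extends to a real grading of $\cB$. Then every simple $(W,\sigma)\in\cZ(\cB)$ is isomorphic to one with $\sigma_X=u_X(\exp\chi_X\ot1)$, where $u$ is a unitary half-braiding and $\chi$ is a real grading.
\end{lmma}
\begin{proof}
Define positive maps on $\End_\cB(W)$ by
\[
\Theta_X(g)=(\tr_X\ot\id)\big(\sigma_X^*(g\ot1)\sigma_X\big).
\]
Then $\Theta_{X\ot Y}=\Theta_Y\Theta_X$. Under the Fourier transform, $\Theta_X$ is the normalized action of $X$ on $\Hom(W\ot W^\sharp,\one)$.

For $X\in\Rep K$, only the part of $W\ot W^\sharp$ in $\Rep K$ matters. That part lies in $\cZ(\Rep K)$, so it is a finite dimensional module over the coordinate ring of $K_{\mathbb C}$, equivariant for conjugation. Its support is finite and invariant under conjugation, hence is the identity element. As $X$ acts by its character, $\Theta_X$ is unipotent. These commuting maps therefore fix a nonzero closed cone of positive elements, and this cone is invariant under $\Lambda$.

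The group $\Lambda$ has a common eigenvector in the cone. To see this, suppose that one term of the upper central series acts by scalars on a nonzero invariant subcone. Commutators of $\Lambda$ with the next term are then positive scalars of determinant one. So the next term acts centrally, and the Perron--Frobenius theorem gives a nonzero invariant subcone on which it acts by scalars. After twisting $\sigma$ by a real grading, we thus obtain a nonzero $g\ge0$ fixed by all $\Theta_E$, $E\in\mathcal E$.

Each simple $X$ lies in $E\ot F$, with $E\in\mathcal E$ simple and $F$ fixed. Hence
\[
\Theta_X(g)\le d(F)^2\Theta_F(g),\qquad g\le d(F)^2\Theta_{\bar F}\Theta_X(g).
\]
So the closed convex hull of the elements $\Theta_X(g)$ is compact and does not contain $0$. It contains a fixed point $g_0$ of $\Theta_S$, where $S$ is a self-conjugate generator of $\cB$. The kernel of $g_0$ is invariant under $\sigma$, so it is zero. Conjugating by $g_0^{1/2}$, we may assume $g_0=1$.

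Now $\tr|\sigma_S|^2=1$. Also $\tr|\sigma_S|^{-2}=1$, because $\sigma_S^{-1}$ is a Fourier transform of $\sigma_{\bar S}$. Thus $\sigma_S$ is unitary, and so is every $\sigma_X$.
\end{proof}

\begin{lmma}\label{free}
In Lemma \ref{LK}, suppose that the twist of $W$ does not have modulus one. Then the braided symmetrizer on $W^{\ot n}$ is invertible for all $n$.
\end{lmma}
\begin{proof}
The grading $\chi$ is a scalar on $W$. So the braiding is $\lambda$ times a unitary, where $\lambda\ne1$ is the modulus of the twist. Let $c_i$ be the braid generators, and put $\gamma=c_1\cdots c_{n-1}$ and $A_n=1+c_1+c_1c_2+\dots+\gamma$. The symmetrizer is a product of shifts of $A_2,\dots,A_n$. As in \cite{Za}, the relations $\gamma c_i=c_{i+1}\gamma$ give
\[
A_n(1-\gamma)=(1-c_1\gamma)A_{n-1}.
\]
Both $1-\gamma$ and $1-c_1\gamma$ are invertible, so each $A_n$ is invertible by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
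\emph{Step 1: removing a finite symmetry.} By Theorem \ref{kac}, $\cP$ is Morita equivalent to an elementary category $\cP'$, with groups $\Lambda\subset\Gamma$. Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $\Hom(\Lambda,\mathbb R)$, and put $\Phi=\Gamma/\Gamma_0$. This is a finite group. By the transfer map, real characters of $\Lambda$ extend to $\Gamma_0$. So Lemmas \ref{LK} and \ref{free} apply to $\cB=\bigoplus_{\gamma\in\Gamma_0}\cP'_\gamma$.

The $\Phi$-grading gives a subcategory $\Rep\Phi\subset\cZ_u(\cP')=\cZ_u(\cP)$. The degrees occurring in an object of $\cZ(\cP')$ have finite conjugacy classes. Such a degree centralizes a subgroup of finite index in $\Lambda$, so it lies in $\Gamma_0$. Hence $V$ has trivial double braiding with $\Rep\Phi$.

Let $\widetilde\cP$ be the de-equivariantization of $\cP$, that is, the category of modules over the commutative central algebra $C(\Phi)$. Its unit need not be simple. The group $\Phi$ acts on it, with $\Hom_{\widetilde\cP}(X,Y)^\Phi=\Hom_\cP(X,Y)$ for $X,Y\in\cP$. Both $\cZ(\widetilde\cP)$ and $\cZ(\cB)$ are the category of local $C(\Phi)$-modules in $\cZ(\cP)$ \cite{Sch}. So $V$ gives an object of $\cZ(\widetilde\cP)\cong\cZ(\cB)$, for which Lemma \ref{tangent}(ii) and (iii) still hold.

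\emph{Step 2: the Cartan matrix.} Let $V_i$ be the composition factors of this object. Their twists $q_{ii}$ are positive and different from $1$. Passing to the associated graded object cannot increase the rank of a symmetrizer. So $d(V_i)^n$ is polynomially bounded by Lemma \ref{free}, and each $V_i$ is invertible. By (E), the double braiding of $V_i$ and $V_j$ is $q_{ii}^{a_{ij}}$ for a Cartan matrix of finite type. Double braidings with the $V_j$ are natural automorphisms which distinguish the composition factors. Hence $V=\bigoplus_iV_i$.

Let $\Sigma=\{i:q_{ii}<1\}$. Since $q_{ii}^{a_{ij}}=q_{jj}^{a_{ji}}$, we have $a_{ij}=0$ for $i\in\Sigma$ and $j\notin\Sigma$. The isomorphism $V\cong V^\sharp$ reverses the $h$-degree. So $V=\bigoplus_{i\in\Sigma}(V_i\oplus V_i^\sharp)$, and the components of $\xi$ are families $\xi^i$ together with the Fourier transforms of their adjoints.

As $V_i$ is invertible, its half-braiding is a unitary half-braiding $u^i$ twisted by $\exp\chi_i$, for a real grading $\chi_i$. The double braiding of $V_i$ with $V_j^\sharp$ is trivial, so $\chi_i(V_j)=\chi_j(V_i)$. Thus $\exp\chi_i(V_j)=q_i^{a_{ij}}$, where $q_i=q_{ii}^{1/2}$. The objects $(V_i,u^i)$ have trivial twists and double braidings. They define a symmetric functor $\Hilb_{\mathbb Z^\Sigma}\to\cZ_u(\widetilde\cP)$, and we omit these tensor factors from the notation.

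\emph{Step 3: the relations.} Put $K_i=\exp\chi_i$ and $E_i=\xi^iK_i^{-1/2}$. Then $K_iE_jK_i^{-1}=q_i^{a_{ij}}E_j$. By \eqref{skew}, $E_i$ acts on a tensor product as
\[
E_i\ot K_i^{-1/2}+K_i^{1/2}\ot E_i .
\]
In the commutator $[E_i,E_j^*]$ on a tensor product, the cross terms cancel. So $\eta=[E_i,E_j^*](K_iK_j)^{1/2}$ is skew-primitive, with values in $(L,\tau)=V_i\ot V_j^\sharp$.

The object $L$ has nontrivial double braiding with both $V_i$ and $V_j^\sharp$. No simple summand of $V$ has this property, so there is no nonzero central morphism $V\to L$. The map $T\mapsto\eta T-(1\ot T)\eta$ vanishes on $\cC$ and satisfies \eqref{rules}. The proof of universality applies equally to values in $\widetilde\cP$, so this map is zero. Thus $\eta$ is natural on $\cP$, and it extends to all objects of $\cP$.

Apply this naturality to $\sigma_X:X\ot V\to V\ot X$, expand by \eqref{skew}, and compress to $V_i$. The result is
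\[
(1-q_{ii}^2)\,\eta_X=\kappa\ot1-\tau_X(1\ot\kappa),
\]
where $\kappa:\one\to L$ is the diagonal entry of $\eta_V$ at $V_i$. If $i\ne j$, then $\chi_i(L)\ne0$, so $\kappa=0$.

Let $\cP_0$ be the corner of $\widetilde\cP$ at a simple summand of the unit. In this corner we have obtained
\[
[E_i,E_j^*]=\delta_{ij}\,\kappa_i(K_i-K_i^{-1})
\]
with scalars $\kappa_i$. Discard any $i$ for which $E_i$ vanishes on the corner. For the others, multiply by $\chi_i$ and take the trace. This shows that $\kappa_i$ is nonzero and has the sign of $\log q_i$. After rescaling $E_i$, we may take $\kappa_i=(q_i-q_i^{-1})^{-1}$. These are the relations of the compact real form of $U_q(\mathfrak g)$. The Serre relations hold automatically in finite dimensional representations.

\emph{Step 4: conclusion.} Let $\widetilde\cC$ have the objects of $\cC$ and all morphisms of $\widetilde\cP$ which commute with $\xi$, and complete it with respect to subobjects. The group $\Phi$ acts on $\widetilde\cC$. By Theorem \ref{full}, $\cC$ is a full subcategory of the equivariantization $\widetilde\cC^\Phi$. It has finite index, since every simple equivariant object is a summand of $C(\Phi)\ot X$ for some $X\in\cC$. Next, $\widetilde\cC^\Phi$ is Morita equivalent to a corner of $\widetilde\cC\rtimes\Phi$. That corner contains, with finite index, the corner $\cC_0$ of $\widetilde\cC$ lying over $\cP_0$. Hence $\cC$ is commensurable with $\cC_0$. The same constructions for $\widetilde\cP$ define $d$ along this chain, so growth is preserved by Lemma \ref{growth}.

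By Step 3, the objects of $\cC_0$ are objects of $\cP_0$ with a $*$-representation of $U_q(\mathfrak g)$, and the morphisms are all the intertwiners. The weights $(\chi_i/\log q_i)_i$ are therefore integral. Their classes modulo the root lattice give a finite grading of $\cC_0$. Let $\cC_1$ be its neutral component, and let $\cD\subset\cP_0$ be the subcategory of weight zero.

A simple object of $\cP_0$ whose weight is in the root lattice is, in a unique way, a monomial in the $V_i$ tensored with a simple object of $\cD$. Thus $\cC_1$ is a subcategory of $\Rep G_q\boxtimes\cD$, where $G$ is the compact adjoint group of $\mathfrak g$. Suppose that it contains a simple object $W\boxtimes D$. Then it contains $W\ot\bar W$. As $G$ is a product of simple adjoint groups, it contains $W$, and hence also $D$. So
\[
\cC_1=\Rep G'_q\boxtimes\cD'
\]
for a direct factor $G'$ of $G$ and a finitely generated subcategory $\cD'\subset\cD$.

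On $\Rep G'_q$, the function $d$ is the classical dimension. On $\cD'$, it is the intrinsic dimension. Apply Theorem \ref{kac} to $\cD'$, and include the resulting compact group among the factors with parameter $1$. The formula for the growth follows from Lemma \ref{growth} and (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cqg}]
Let $\Pi$ be the forgetful functor. Then $v(r)$ is the growth function of the algebra $\cO(\mathbb G)$ \cite{DPR}. The $*$-subalgebras of the flag algebra are coideal $*$-subalgebras of $\cO(\mathbb G)$. Under the second hypothesis, the finite ones are trivial, which is all that the proof of Theorem \ref{main} uses. For a domain this hypothesis holds, since a finite dimensional domain over $\mathbb C$ is $\mathbb C$.

Connectedness was needed only to show that the chain $A_n$ in Corollary \ref{fg} stabilizes. A coideal $*$-subalgebra is determined by the one-sided ideal of $\cO(\mathbb G)$ that its augmentation ideal generates \cite{Ch}. So the chain also stabilizes when $\cO(\mathbb G)$ is noetherian.
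\end{proof}

\begin{proof}[Proof of Corollary \ref{incl}]
The case $Q=\one$ says that the random walk defined by $S$ has only constant bounded harmonic functions. Its Poisson boundary is then a unitary tensor functor $\Pi$, into a category with simple unit, such that $d(X)=\|X\|$ \cite{NY2}. Shrink its target as in Section \ref{s5}. Lemma \ref{mart} did not use connectedness, so it applies.

Suppose that a connected Q-system $Q\ne\one$ has a character in $\cP$. Then there is a $Q$-bimodule projection $z\ne0,1$ in $\End_\cP(Q)$. By Lemma \ref{mart}, $1\ot z$ is an $L^2$-limit of elements of $\End_\cC(S^{\ot n}\ot Q)$. Normalize the product of $Q$ by $mm^*=1$. The maps $T\mapsto(1\ot m)(T\ot1)(1\ot m^*)$ are uniformly bounded in $L^2$, fix $1\ot z$, and take values in the module maps. So $1\ot z$ is a nontrivial central projection in the von Neumann algebra generated by the tower $\End_Q(S^{\ot n}\ot Q)$. This contradicts total ergodicity. Hence $\Pi$ is connected, and Theorem \ref{main} applies.
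\end{proof}

\section{Appendix}

\subsection{The Temperley--Lieb--Jones category}
For $\cC=\Rep SU_q(2)$ with $0<q<1$, the intrinsic dimension grows exponentially, while the classical dimension gives $v(r)\asymp r^3$. Here $\cP=\Rep\mathbb T$, and $\cO$ is the algebra of the standard Podle\'s sphere. The object $V$ is the sum of the two roots. Theorem \ref{full} recovers the Temperley--Lieb algebras as the commutants of $U_q(\mathfrak{sl}_2)$.

\subsection{A disconnected example}
Let $\mathcal F$ be the Fibonacci category, and let $\cC$ be the equivariantization of the free product $\mathcal F*\mathcal F$ by the flip. Its simple objects are $\one$, an invertible object $g$ of order two, and the sums $X_n$ of the two alternating words of length $n\ge1$. With $X_0=\one\oplus g$, the fusion rules are
\[
g\ot X_n\cong X_n,\qquad X_1\ot X_n\cong X_{n-1}\oplus X_n\oplus X_{n+1}\qquad(n\ge1).
\]
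So $d(g)=1$ and $d(X_n)=n+2$ define a dimension function of cubic growth. Testing on balls shows that $d(X)=\|X\|$. The fusion rules are commutative, so the random walk is ergodic. By \cite{NY2}, $d$ comes from a unitary tensor functor.

However, $\cC$ is not commensurable with any $\Rep K_q\boxtimes\Hilb_\Lambda^\omega$. The number of simple objects in a ball of $\cC$ grows linearly. This is a commensurability invariant by the proof of Lemma \ref{growth}(i), because $Y\ot X$ has at most $d_0(Y)^2$ summands for simple $X$. The only candidates are thus $\Hilb_{\mathbb Z}$ and $\Rep SO_q(3)$, whose $L^2$-Betti numbers vanish \cite{PSV}. The vanishing of the first $L^2$-Betti number is also a commensurability invariant \cite{PSV,KRVV}. But the free product formula of \cite{PSV} gives
\[
\beta_1^{(2)}(\mathcal F*\mathcal F)=1-\frac{4}{5+\sqrt5}>0 .
\]
So connectedness cannot be omitted from Theorem \ref{main}.

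\end{document}
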